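\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Theor}{Theorem}[section]
\newtheorem{prop}[Theor]{Proposition}
\newtheorem{lem}[Theor]{Lemma}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{{\bf Q}_{\pm}}
\newcommand{\F}{{\bf F}_{\pm}}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp density conditions for optimal transport maps]{On the Sharp Density Conditions for the Regularity of\\ Center-Outward Quantile Functions\\ and Optimal Transport Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Center-outward quantile functions are known to be continuous outside the origin when the density is locally bounded away from zero and infinity. The same assumption appears in Caffarelli's continuity theorem for optimal transport maps and in the $W^{2,1}$ estimate of De Philippis and Figalli. We determine how far it can be relaxed. Suppose that the averages of the density over sets of volume $e^{-t}$ lie between $\lambda(t)$ and $\Lambda(t)$. We prove that the optimal map is a Sobolev homeomorphism if $\int^\infty\sqrt{\lambda/\Lambda}\,dt=\infty$, and that this condition is necessary in every dimension $d\geq2$. For $d\geq 3$ it is necessary even for continuity. In the plane continuity holds under a weaker condition, which we also find exactly.
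\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ and let $\mathrm U_d$ be the probability measure on the unit ball $B_1\subset\R^d$ with density $\mathrm u_d(x)=c_d|x|^{1-d}$. If $\mathrm P=\mathrm p(y)dy$ is a probability measure on $\R^d$, there is an a.e.\ unique gradient of a convex function $\Q=\nabla\varphi$ pushing $\mathrm U_d$ to $\mathrm P$ \cite{Mc}. This map and its inverse $\F=\nabla\varphi^*$ are the \emph{center-outward quantile and distribution functions} of \cite{CGHH,HBCM}. Their use in statistics depends on their continuity. It is continuity that makes the contours $\Q(\partial B_r)$ closed and nested, and the Glivenko--Cantelli theorem of \cite{HBCM} relies on it.

On the line, every a.e.\ positive density has continuous distribution and quantile functions. In higher dimension, Figalli \cite{Fi} proved that $\Q$ is a homeomorphism from $B_1\setminus\{0\}$ onto $\R^d\setminus K$, with $K:=\partial\varphi(0)$, provided $\mathrm p$ is locally bounded away from zero and infinity. Other supports were treated in \cite{BGH,BG}, under the same kind of bounds.

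These bounds come from the general regularity theory. Optimal maps between convex domains with densities bounded above and below are H\"older continuous by the work of Caffarelli \cite{C1,C3}. They are locally of class $W^{1,1}$ by De Philippis and Figalli \cite{DF}, and in fact $W^{1,1+\eps}$ \cite{DFS,Sc}. The theory extends to measures that are doubling on convex sets, or satisfy related structural conditions \cite{C2,JS,FJ,Ma}. Without such structure something must be assumed on the size of the densities: the examples of Wang \cite{Wa} show that the exponents degenerate with the bounds, and Mooney \cite{Mo} showed that an upper bound alone does not give Sobolev regularity. The purpose of this paper is to find the exact size conditions under which continuity and Sobolev regularity hold.

We call \emph{gauges} a nonincreasing function $\lambda:[0,\infty)\to(0,1]$ and a nondecreasing function $\Lambda:[0,\infty)\to[1,\infty)$ such that, for some constant $C$,
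\begin{equation}\label{eq:gauge}
\Lambda(2t+1)\leq C\Lambda(t),\qquad \lambda(t)\leq C\lambda(2t+1)\qquad\forall\,t\geq0.
\end{equation}
We say that a measure $\mu$ is \emph{$(\lambda,\Lambda)$-pinched} in a bounded open set $D$ if, for some $C$,
\begin{equation}\label{eq:pinch}
C^{-1}\lambda(t_E)\leq\frac{\mu(E)}{|E|}\leq C\Lambda(t_E),\qquad t_E:=\log_+\frac1{|E|},
\end{equation}
for all Borel sets $E\subset D$ of positive Lebesgue measure $|E|$. This condition depends only on the distribution of the values of the density, and not on where they are taken. Constant gauges give the classical assumption. Set
$$
\J:=\int_0^\infty\sqrt{\frac{\lambda(t)}{\Lambda(t)}}\,dt .
$$
If $d\geq3$ we put $\J_F=\J_Q:=\J$, while for $d=2$ we put
$$
\J_F:=\iint_{0<s<t}\sqrt{\frac{\lambda(s)}{\Lambda(t)}}\,ds\,dt,\qquad
\J_Q:=\iint_{0<t<s}\sqrt{\frac{\lambda(s)}{\Lambda(t)}}\,ds\,dt .
$$
In all cases $\J=\infty$ implies $\J_F=\J_Q=\infty$.

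\begin{Theor}\label{thm:co}
Let $\mathrm P$ be a probability measure on $\R^d$ that is $(\lambda,\Lambda)$-pinched in every ball. Then $K$ is a compact convex set of measure zero, and the following hold.
\begin{itemize}
\item[(a)] If $\J_F=\infty$, then $\F$ is continuous on $\R^d$.
\item[(b)] If $\J_F=\J_Q=\infty$, then $\Q$ is a homeomorphism from $B_1\setminus\{0\}$ onto $\R^d\setminus K$.
\item[(c)] If $\J=\infty$, then $\Q\in W^{1,1}_{\rm loc}(B_1\setminus\{0\})$ and $\F\in W^{1,1}_{\rm loc}(\R^d\setminus K)$.
\end{itemize}
\end{Theor}

The same conditions govern general optimal transport maps, where both densities may degenerate. To state the estimates, define
$$
\Theta(s):=\exp\biggl(\int_0^{\log_+s}\sqrt{\frac{\lambda(t)}{\Lambda(t)}}\,dt\biggr).
$$

\begin{Theor}\label{thm:ot}
Let $\mu$ and $\nu$ be probability measures on bounded open convex sets $X,Y\subset\R^d$. Assume that $\mu$ is $(\lambda_1,\Lambda_1)$-pinched in $X$ and $\nu$ is $(\lambda_2,\Lambda_2)$-pinched in $Y$, and set $\lambda:=\lambda_1/\Lambda_2$ and $\Lambda:=\Lambda_1/\lambda_2$. Let $T$ be the optimal map from $\mu$ to $\nu$ for the quadratic cost.
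\begin{itemize}
\item[(a)] If $\J_F=\J_Q=\infty$, then $T$ is a homeomorphism from $X$ onto $Y$.
\item[(b)] If $\J=\infty$, then $T\in W^{1,1}_{\rm loc}(X)$. Moreover, for each compact set $\mathcal C\subset X$ there are $\eps,C>0$ such that
$$
|T(x)-T(x')|\leq C\,\Theta\Bigl(\frac1{|x-x'|}\Bigr)^{-\eps}\quad\forall\,x\neq x'\in\mathcal C,\qquad
\int_{\mathcal C}|\nabla T|\,\Theta(|\nabla T|)^{\eps}\,dx\leq C .
$$
The same holds for $T^{-1}$.
\end{itemize}
\end{Theor}

None of these hypotheses can be weakened.

\begin{Theor}\label{thm:ex}
For any $d\geq 2$ and any gauges, in each of the cases below there is a probability measure $\mathrm P$, $(\lambda,\Lambda)$-pinched in every ball and with $K=\{0\}$, that has the stated property.
\begin{itemize}
\item[(a)] If $\J_F<\infty$: $\F$ is discontinuous at some point of $\R^d\setminus K$.
\item[(b)] If $\J_Q<\infty$: $\Q$ is discontinuous at some point of $B_1\setminus\{0\}$.
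\item[(c)] If $\J<\infty$: $\F\notin W^{1,1}_{\rm loc}(\R^d\setminus K)$.
\end{itemize}
The same three statements hold with $T$ and $T^{-1}$ in place of $\F$ and $\Q$, where $T$ is the optimal map from a $(\lambda,\Lambda)$-pinched measure on a ball to the normalized Lebesgue measure on that ball.
\end{Theor}

\begin{rmk}{\rm
Take $\Lambda(t)=(1+t)^a$ and $\lambda(t)=(1+t)^{-b}$. Pinching then says that $\exp(\eps\,\mathrm p^{1/a})$ and $\exp(\eps\,\mathrm p^{-1/b})$ are integrable for some $\eps>0$; a zero exponent corresponds to a uniform bound. The exact ranges of validity are:
$$
\begin{array}{l|c|c}
&d=2&d\geq3\\ \hline
\F\text{ continuous}&a\leq2\ \text{ or }\ a+b\leq4&a+b\leq2\\
\text{homeomorphism}&a+b\leq4&a+b\leq2\\
\text{Sobolev homeomorphism}&a+b\leq2&a+b\leq2
\end{array}
$$
In particular, in every dimension it suffices that $\mathrm p$ and $1/\mathrm p$ be locally exponentially integrable, for instance locally in $BMO$. This is an analogue, for the Monge--Amp\`ere equation, of the theorems of Lehto and David on the degenerate Beltrami equation (see \cite[Chapter 20]{AIM}). Note that sharpness refers to the whole class of pinched measures. A particular measure, such as a doubling one, may behave better.
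}\end{rmk}

\begin{rmk}{\rm
The proof of continuity uses the tilted sections of \cite{C1,C3}, together with a refinement of Alexandrov's estimate (Lemma \ref{lem:layer}) that plays the role of the barrier in \cite{C1}. In the plane we also sharpen an argument of \cite{C4,Fi}; for bounded densities, the resulting propagation of singularities is close to \cite[Theorem 1.4]{Mo}.

For the Sobolev estimate we keep from \cite{DF} the idea of reversing a maximal inequality, and we absorb the error as is done for mappings of finite distortion. The covering arguments of \cite{DF,DFS,Sc} are not available, since the geometry of sections degenerates. They are replaced by an inequality valid for all smooth convex functions (Lemma \ref{lem:max}). With constant gauges this gives a short proof of the result of \cite{DFS,Sc}.

The examples are a modification of Pogorelov's singular solution and a staircase laminate in the spirit of \cite{Fa,LM}.
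}\end{rmk}

\section{Proof of Theorems \ref{thm:co} and \ref{thm:ot}}

We write $c,C$ for positive constants that may change from line to line, and $A\approx B$ if $cA\leq B\leq CA$. The Monge--Amp\`ere measure of a convex function $u$ is $\mu_u(E):=|\partial u(E)|$. A \emph{contact set} of $u$ is a set on which $u$ coincides with one of its supporting affine functions. The contact sets of $u$ are the subdifferentials of its Legendre transform $u^*$.

We use the following standard facts (see \cite{Fb}). The absolutely continuous part of $\mu_u$ has density $\det D^2u$, where $D^2u$ is the pointwise Hessian, which exists a.e. The measure $\mu_u$ is weakly continuous under locally uniform convergence of $u$. If $\nabla u$ pushes $\mu$ to $\nu$ and both measures are absolutely continuous, then
\begin{equation}\label{eq:push}
\mu(E)=\nu(\partial u(E))\qquad\text{for all Borel sets $E$ in the interior of the domain of $u$.}
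\end{equation}

\subsection{Pinched measures}
By \eqref{eq:gauge} we have $\Lambda(s)\leq C(1+s-t)^C\Lambda(t)$ for $s\geq t$, and likewise for $1/\lambda$. In particular these functions grow at most polynomially. Also, replacing $t$ by $At+B$ changes them only by bounded factors. We record three consequences.

First, the upper bound in \eqref{eq:pinch} implies that $\mu$ is absolutely continuous and
\begin{equation}\label{eq:upper}
\mu(E)\leq C\Lambda(t)\bigl(|E|+e^{-t}\bigr)\qquad\forall\,t\geq0 .
\end{equation}

Second, $f\,dx$ is pinched in $D$ if and only if, for some $C$, the sets
$$N_t:=\bigl\{x\in D:\ f(x)\notin[\lambda(t)/C,\,C\Lambda(t)]\bigr\}$$
satisfy $|N_t|\leq Ce^{-t}$. In that case
\begin{equation}\label{eq:Nt}
\int_{N_t}\Bigl(1+f+\frac1f\Bigr)dx\leq Ce^{-t/2}\qquad\forall\,t\geq0.
\end{equation}
Indeed, the bound on $|N_t|$ follows by applying \eqref{eq:pinch} to the two parts of $N_t$. It implies \eqref{eq:Nt} by summing over the sets $N_{t+k}\setminus N_{t+k+1}$. Conversely, \eqref{eq:Nt} with $t=2t_E+C$ gives \eqref{eq:pinch}.

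Third, pinching passes to the Monge--Amp\`ere measure. Suppose that $\mu(E)=\nu(E')$. If $\mu$ satisfies the upper bound with $\Lambda_1$ and $\nu$ the lower bound with $\lambda_2$, then
\begin{equation}\label{eq:tr1}
|E'|\leq C\,\frac{\Lambda_1}{\lambda_2}(t_E)\,|E| .
\end{equation}
This is trivial when $|E'|\leq|E|$, and otherwise it follows from $t_{E'}\leq t_E$. Suppose instead that $\mu$ satisfies the lower bound with $\lambda_1$ and $\nu$ the upper bound with $\Lambda_2$. Exchanging roles in \eqref{eq:tr1} gives $|E|\leq C\frac{\Lambda_2}{\lambda_1}(t_{E'})|E'|\leq C|E'|^{1/2}$. Thus $t_{E'}\leq2t_E+C$, and
\begin{equation}\label{eq:tr2}
|E'|\geq c\,\frac{\lambda_1}{\Lambda_2}(t_E)\,|E| .
\end{equation}

\subsection{Contact sets}

\begin{lem}\label{lem:layer}
Let $S$ be an open convex subset of a ball $V$. Let $w\in C(\overline S)$ be convex, with $w=0$ on $\partial S$, $w\geq-4h$, and $w(\bar x)\leq-h$ at some point $\bar x\in S$. Given a nonconstant affine function $\ell$, set
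$$
\delta:=\frac{\sup_S\ell-\ell(\bar x)}{\sup_S\ell-\inf_S\ell},\qquad t:=\log\frac1h .
$$
Then the following hold for $h$ small.
\begin{itemize}
\item[(i)] If $\mu_w$ satisfies the upper bound in \eqref{eq:pinch}, then $\delta\,|S|\geq c\,h^{d/2}\Lambda(t)^{-1/2}$.
\item[(ii)] Suppose that $\mu_w$ satisfies the lower bound in $S\cap B_\rho(x_*)$ for some $x_*\in S$, and that $|S|\geq c_0h^d$. Then $|S|\leq C\,h^{d/2}\lambda(t)^{-1/2}$.
\end{itemize}
The constants and the smallness of $h$ depend only on $d$, $V$, $\rho$, $c_0$, the gauges, and the constant in \eqref{eq:pinch}.
\end{lem}

\begin{proof}
(i) We claim that there is a Borel set $E\subset S$ with
\begin{equation}\label{eq:layer}
|E|\leq C_d\,\delta|S|,\qquad\mu_w(E)\geq\frac{h^d}{C_d\,\delta|S|}.
\end{equation}
The claim is affine invariant. By John's lemma we may therefore assume that $B_1\subset S\subset B_d$, $h=1$, and $\ell=x_1$.

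Every $p$ with $\sup_{z\in S}\langle p,z-\bar x\rangle<1$ belongs to $\partial w(S)$. Hence $\partial w(S)$ contains the convex hull of $B_{1/(2d)}$ and $e_1/(4d\delta)$. The part of this hull where $p_1\geq1/(8d\delta)$ has volume at least $c/\delta$. If such a $p$ lies in $\partial w(x)$ and $x+se_1\in S$, then $0\geq w(x)+sp_1$, so $s\leq32d\delta$. Thus $x$ belongs to $E:=\{x\in S: x+33d\delta e_1\notin S\}$, which has measure at most $C\delta$. This proves \eqref{eq:layer}.

Now apply \eqref{eq:upper} with $2dt$ in place of $t$. We get
$$
\frac{c\,h^d}{\delta|S|}\leq \Lambda(t)\bigl(\delta|S|+h^{2d}\bigr).
$$
Since $\delta|S|\leq|V|$, the term $\Lambda(t)h^{2d}$ can be absorbed for $h$ small, and (i) follows.

(ii) For a fixed small $\theta$, the set $x_*+\theta(S-x_*)$ lies in $S\cap B_\rho(x_*)$. It contains an ellipsoid $E$ with $|E|\approx|S|$. Let $E'$ be the concentric ellipsoid of half the size. As $w$ oscillates by at most $4h$ on $E$, we have $\mu_w(E')\leq Ch^d/|E|$. On the other hand $\mu_w(E')\geq c\lambda(t)|S|$, because $t_{E'}\leq Ct$.
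\end{proof}

In the plane (ii) can be improved by means of the following lemma. We set $\beta(t):=\int_t^\infty\sqrt{\lambda(s)}\,ds\in(0,\infty]$.

\begin{lem}\label{lem:plane}
Let $\rho<1$, and let $u\geq0$ be convex in a neighborhood of $[-\rho,\rho]^2\subset\R^2$, with $\mu_u$ $(\lambda,\Lambda)$-pinched there. Assume that $u=0$ on $[-\rho,\rho]\times\{0\}$. Then, for $0<r\leq\rho/2$,
$$
\beta\Bigl(\log\frac1r\Bigr)\leq \frac Cr\,\max_{|x_1|\leq\rho}u(x_1,2r).
$$
\end{lem}

\begin{proof}
Fix $\eta\in C_c^\infty(-\rho,\rho)$, a function of $x_1$, with $\eta=1$ on $[-\rho/2,\rho/2]$. For $x_2>0$ consider the nonnegative matrix
$$
A:=\begin{pmatrix}\eta^2/x_2^2&\eta\eta'/x_2\\ \eta\eta'/x_2&\eta'^2+\eta^2\end{pmatrix},\qquad\det A=\frac{\eta^4}{x_2^2}.
$$
If $u$ is smooth, the arithmetic-geometric inequality and integration by parts in $x_1$ give
$$
2\int\frac{\eta^2}{x_2}\sqrt{\det D^2u}\;dx_1\leq\int{\rm tr}(AD^2u)\,dx_1
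=\frac{d}{dx_2}\int\Bigl((\eta'^2+\eta^2)\,\partial_2u-(\eta^2)''\frac u{x_2}\Bigr)dx_1 .
$$
Integrate over $x_2\in(r',r)$. The right hand side is then controlled by the values of $|\partial_2u|+|u|/x_2$ on the lines $x_2=r'$ and $x_2=r$. By mollification and Fatou's lemma, the resulting inequality holds for the given $u$. Convexity gives $0\leq u/x_2\leq\partial_2u\leq u(x_1,2r)/r$ for $0<x_2\leq r$. Letting $r'\to0$ we obtain
$$
\int_0^r\!\!\int_{-\rho/2}^{\rho/2}\frac{\sqrt{\det D^2u}}{x_2}\,dx_1dx_2\leq\frac Cr\max_{|x_1|\leq\rho}u(x_1,2r).
$$
Since $|N_t|\leq Ce^{-t}$, we have $\det D^2u\geq c\lambda(\log(2^k/r))$ on at least half of each rectangle $[-\rho/2,\rho/2]\times[2^{-k-1}r,2^{-k}r]$. Summing over $k\geq0$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:loc}
Let $u$ be convex in an open convex set $\Omega$, and let $x_0\in\Omega$ be an exposed point of a contact set $\Sigma$. Then $\mu_u$ charges every neighborhood of $x_0$. Moreover, if $\J_Q=\infty$, the following two conditions cannot both hold:
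\begin{itemize}
\item[-] $\mu_u$ satisfies the upper bound in \eqref{eq:pinch} near $x_0$;
\item[-] for some $\hat x\in\Sigma\setminus\{x_0\}$, $\mu_u$ satisfies the lower bound near each point of the open segment $(x_0,\hat x)$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $u\geq0$ and $\Sigma=\{u=0\}$. Let $\ell$ be affine, with $\ell(x_0)=0$ and $\ell<0$ on $\Sigma\setminus\{x_0\}$. Let $V\subset\subset\Omega$ be a small ball centered at $x_0$. Choose $a>0$ such that $\ell<-a$ on $\Sigma\cap\partial V$, and set
$$
S_\eps:=\{u<\eps(\ell+a)\},\qquad m(\eps):=\sup_{S_\eps}\ell .
$$
For $\eps$ small we have $B_{c\eps}(x_0)\subset S_\eps\subset V$. In particular $\mu_u(V)\geq\mu_u(S_\eps)>0$. Also, $m(\eps)\downarrow0$ as $\eps\downarrow0$.

Assume now that both conditions hold, the first one in $V$. Fix $x_*\in(x_0,\hat x)$ with $\ell(x_*)>-a$, so that $x_*\in S_\eps$ for every $\eps$. Let
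$$w:=u-\eps(\ell+a),\qquad h:=a\eps/2,$$
and let $\bar x$ be a maximum point of $\ell$ on $\overline{S_{\eps/2}}$. Then $w(\bar x)\leq-h$, and $w\geq-\eps(a+m(\eps))\geq-4h$ in $S_\eps$ for $\eps$ small. The oscillation of $\ell$ on $S_\eps$ is at least $|\ell(x_*)|$. So, with $t:=\log(1/\eps)$, Lemma \ref{lem:layer}(i) yields
\begin{equation}\label{eq:gain}
m(\eps)-m(\eps/2)\geq\frac{c\,\eps^{d/2}}{|S_\eps|\sqrt{\Lambda(t)}}.
\end{equation}

If $d\geq3$, Lemma \ref{lem:layer}(ii) shows that the right hand side is at least $c\sqrt{\lambda(t)/\Lambda(t)}$.

If $d=2$, choose coordinates centered at $x_*$ in which the segment is horizontal. For a fixed small $\rho$, all the sets $S_\eps$ contain $[-2\rho,2\rho]\times\{0\}$. Let $W:=\sup_{S_\eps}|x_2|\geq c\eps$; after a reflection, $W=\sup_{S_\eps}x_2$. By convexity $\overline{S_\eps}\supset[-\rho,\rho]\times[0,cW]$, and $u\leq C\eps$ on this set. Lemma \ref{lem:plane} then gives $\beta(t)\leq C\eps/W$; in particular $\beta$ is finite. Hence $|S_\eps|\leq CW\leq C\eps/\beta(t)$, and the right hand side of \eqref{eq:gain} is at least $c\beta(t)/\sqrt{\Lambda(t)}$.

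In both cases, summing \eqref{eq:gain} over $\eps=2^{-k}$ shows that $\J_Q<\infty$, a contradiction.
\end{proof}

Observe that replacing $(\lambda,\Lambda)$ by the \emph{dual gauges} $(1/\Lambda,1/\lambda)$ exchanges $\J_F$ and $\J_Q$, and preserves $\J$ and $\Theta$.

\subsection{A reverse maximal inequality}
In this subsection $v:\R^d\to\R$ is smooth, convex and $L$-Lipschitz, and $D^2v$ is bounded and positive definite. Note that $\mu_v$ is a finite measure. We write $v_1,v_{11}$ for the derivatives in the direction $e_1$, and define
$$
\M(z):=\sup_{s\in\R}\Delta(z,s),\qquad\Delta(z,s):=\frac2{s^2}\bigl(v(z+se_1)-v(z)-sv_1(z)\bigr),\qquad\Delta(z,0):=v_{11}(z).
$$
The function $\Delta$ is smooth and bounded, and $\Delta(z,s)\leq4L/|s|$. So the supremum is attained, and $\M\geq v_{11}$ is bounded and locally Lipschitz.

Fix $M>0$ and a line parallel to $e_1$. On this line, $\M\leq M$ exactly at the points where $v-Mz_1^2/2$ coincides with its concave envelope. Hence the line meets the open set $\mathcal O_M:=\{\M>M\}$ in a union of bounded intervals, on each of which the envelope is affine. We call these intervals \emph{chords}. The derivative of $v-Mz_1^2/2$ is the same at the two ends of a chord $I$, so
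\begin{equation}\label{eq:chord}
\int_Iv_{11}=M|I|,\qquad\text{and in particular}\quad|I|\leq\frac{2L}M .
\end{equation}

\begin{lem}\label{lem:max}
Let $\chi:[0,\infty)\to(0,\infty)$ be a locally bounded Borel function such that $\int_0^M\chi\leq AM\chi(M)$ for all $M>0$. Then
$$
\int_{\R^d}\chi(\M)\,\frac{\M^2}{v_{11}}\,d\mu_v\leq(1+dA)^2\int_{\R^d}\chi(\M)\,v_{11}\,d\mu_v .
$$
\end{lem}

\begin{proof}
Define
\begin{equation}\label{eq:vM}
v^M(z):=\sup_{\tau\in[0,1],\,s\in\R}\Bigl\{(1-\tau)\,v(z-\tau se_1)+\tau\,v\bigl(z+(1-\tau)se_1\bigr)-\frac M2\tau(1-\tau)s^2\Bigr\}.
\end{equation}
On each line parallel to $e_1$, the function $v^M-Mz_1^2/2$ is the concave envelope of $v-Mz_1^2/2$. Thus $\{v^M>v\}=\mathcal O_M$. Being a supremum of convex functions, $v^M$ is convex on $\R^d$.

Since $0\leq v^M-v\leq L^2/M$, the set $\partial v^M(\R^d)$ lies in the closure of the convex set $\nabla v(\R^d)$. Therefore $\int_{\R^d}\det D^2v^M\leq\mu_v(\R^d)$. Outside $\mathcal O_M$ the function $v$ touches $v^M$ from below, so $D^2v^M\geq D^2v$ a.e.\ there. Subtracting, we find
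\begin{equation}\label{eq:mass}
\int_{\mathcal O_M}\det D^2v^M\,dz\leq\mu_v(\mathcal O_M).
\end{equation}

We next bound the integrand from below. Let $I$ be a chord with endpoints $z^\pm$. Let $z=(1-\tau)z^-+\tau z^+\in I$ be a point where $v^M$ is twice differentiable. There $v^M_{11}=M$. Moreover, one of the competitors in \eqref{eq:vM} touches $v^M$ from below at $z$, which gives
$$
D^2v^M(z)\geq(1-\tau)D^2v(z^-)+\tau D^2v(z^+).
$$
The quantity $\det H/H_{11}$ is the determinant of a Schur complement of $H$. It is therefore monotone on positive definite matrices, and it is homogeneous of degree $d-1$. Setting $g:=\det D^2v/v_{11}$, we deduce that
$$
\det D^2v^M(z)\geq M\max\bigl\{(1-\tau)^{d-1}g(z^-),\ \tau^{d-1}g(z^+)\bigr\}.
$$
We integrate along the chords and use \eqref{eq:mass}. Labelling the lines by $z'\in\R^{d-1}$, this gives
\begin{equation}\label{eq:ends}
M\int_{\R^{d-1}}\sum_{I}|I|\,\bigl(g(z^-)+g(z^+)\bigr)\,dz'\leq2d\,\mu_v(\mathcal O_M).
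\end{equation}

It remains to integrate in $M$. Let $z$ be a point where $\M>v_{11}$ and $\partial_1\M$ exists, and let $s\neq0$ maximize $\Delta(z,\cdot)$. The function $r\mapsto\Delta(z+re_1,s-r)$ touches $r\mapsto\M(z+re_1)$ from below at $r=0$. Differentiating it, we get
$$
s\,\partial_1\M(z)=2\bigl(\M(z)-v_{11}(z)\bigr).
$$
In particular the maximizer $s=s(z)$ is unique. Hence $z$ and $z+se_1$ are the endpoints of a chord of $\mathcal O_{\M(z)}$. By the one-dimensional area formula on each line, and then by \eqref{eq:ends},
$$
2\int\chi(\M)\,\M\,(\M-v_{11})\,g\,dz=\int_{\{\M>v_{11}\}}\chi(\M)\,\M\,g\,|s|\,|\partial_1\M|\,dz\leq2d\int_0^\infty\chi(M)\,\mu_v(\mathcal O_M)\,dM .
$$
The last integral equals $\int\bigl(\int_0^{\M}\chi\bigr)d\mu_v$, and $g\,dz=d\mu_v/v_{11}$. Therefore
$$
\int\chi(\M)\frac{\M^2}{v_{11}}\,d\mu_v\leq(1+dA)\int\chi(\M)\,\M\,d\mu_v<\infty .
$$
The Cauchy--Schwarz inequality applied to the right hand side concludes the proof.
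\end{proof}

\subsection{Interior estimates}

\begin{prop}\label{prop:sob}
Let $u$ be strictly convex in a ball $V$, let $\mu_u$ be $(\lambda,\Lambda)$-pinched in $V$, and assume that $\J=\infty$. Then $u\in W^{2,1}_{\rm loc}(V)$. For each compact set $\mathcal C\subset V$ there are $\eps,C>0$ such that
\begin{equation}\label{eq:sob}
\int_{\mathcal C}|D^2u|\,\Theta(|D^2u|)^\eps\,dx\leq C .
\end{equation}
Moreover, for $x\in\mathcal C$, $p\in\partial u(x)$ and $h$ small, the section $S_h:=\{u<u(x)+\langle p,\cdot-x\rangle+h\}$ satisfies
\begin{equation}\label{eq:diam}
{\rm diam}\,S_h\leq C\,\Theta(1/h)^{-\eps}.
\end{equation}
\end{prop}

\begin{proof}
By strict convexity, $S_{2h}$ stays in a fixed compact subset of $V$ for $h$ small, uniformly in $x\in\mathcal C$. It also contains $B_{ch}(x)$. Apply both parts of Lemma \ref{lem:layer} in $S_{2h}$, with $\bar x\in\overline{S_h}$. We see that the width of $S_h$ in any direction is at most $1-c\sqrt{\lambda/\Lambda}\,(\log\frac1h)$ times that of $S_{2h}$. Iterating gives \eqref{eq:diam}.

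It suffices to prove \eqref{eq:sob} near a given point, which we take to be the origin. After subtracting an affine function and multiplying by a constant, we may assume that $u(0)=\min u=-1$ and $S:=\{u<0\}\subset\subset V$.

\smallskip
\emph{Step 1: approximation.} Let $f_j$ be mollifications of the density of $\mu_u$. They are smooth and positive on $\overline S$. They satisfy \eqref{eq:pinch} in $S$ with the same constant, since \eqref{eq:pinch} is preserved by averaging translates. Let $u_j$ be the Alexandrov solution of $\det D^2u_j=f_j$ in $S$ with $u_j=0$ on $\partial S$. By the classical theory \cite[Chapters 2--4]{Fb}, $u_j$ is smooth in $S$ and $u_j\to u$ uniformly.

Fix $j$ large and set $w:=u_j+\frac12$ and $S':=\{w<0\}\subset\subset S$. On $S'$ we have
$$
|w|\leq1,\qquad|\nabla w|\leq C,\qquad\tfrac14\leq -w(0)\leq\sigma:=\langle x,\nabla w\rangle-w\leq C .
$$
From now on no constant depends on $j$.

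\smallskip
\emph{Step 2: a projective change of variables.} We send $\partial S'$ to infinity by setting
$$
z:=\frac{x}{|w(x)|},\qquad v(z):=\frac1{|w(x)|}.
$$
The Jacobian matrix $Z:=\partial z/\partial x=|w|^{-1}({\rm Id}+|w|^{-1}x\otimes\nabla w)$ has determinant $\sigma|w|^{-d-1}$. Along each ray from the origin, $|z|$ increases from $0$ to $\infty$. So $x\mapsto z$ is a diffeomorphism from $S'$ onto $\R^d$. Direct differentiation gives
\begin{equation}\label{eq:proj}
\nabla v=\frac{\nabla w}\sigma,\qquad Z^TD^2v\,Z=\frac{D^2w}{\sigma|w|},\qquad\det D^2v=\Bigl(\frac{|w|}\sigma\Bigr)^{d+2}f_j .
\end{equation}
Thus $v$ is convex and $C$-Lipschitz, and $v\approx1+|z|$. Since $|Z^{-1}|\leq C|w|$, the Hessian $D^2v$ is bounded (not uniformly in $j$). Hence the previous subsection applies to $v$.

Let $\omega(z):=(1+|z|^2)^{-(d+2)/2}$ and write $\det D^2v=f\omega$. Then $f(z)\approx f_j(x)$ and $\omega\,dz\leq C\,dx$. So \eqref{eq:Nt} provides sets $N_t\subset\R^d$ such that
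\begin{equation}\label{eq:Nt2}
c\lambda(t)\leq f\leq C\Lambda(t)\ \text{ outside }N_t,\qquad\int_{N_t}\Bigl(f+\frac1f\Bigr)\omega\,dz\leq Ce^{-t/2}.
\end{equation}
Also, integrating by parts, $\int v_{11}\,\omega\,dz\leq C$.

\smallskip
\emph{Step 3: the estimate for $v_{11}$.} Let $\eps\in(0,1)$ and $\Psi:=\Theta^\eps$. For $M\geq0$ put
$$
\bar\lambda(M):=\lambda(\log_+M),\qquad\bar\Lambda(M):=\Lambda(\log_+M),\qquad k:=\sqrt{\bar\lambda/\bar\Lambda}.
$$
Then $\Psi$ is nondecreasing and equals $1$ on $[0,1]$. For $M>1$ we have $M\Psi'=\eps k\Psi$ and $\Psi(M)\leq M$. By \eqref{eq:gauge}, both $\chi=\Psi/\bar\Lambda$ and $\chi=k\Psi$ satisfy $\int_0^M\chi\leq CM\chi(M)$, with $C$ independent of $\eps$.

In the integrals below, the functions $\Psi,k,\bar\lambda,\bar\Lambda$ are evaluated at $\M(z)$. We compare the two finite quantities
$$
\mathcal A:=\int\Psi\,v_{11}\,\omega\,dz,\qquad\mathcal B:=\int k\Psi\,\M\,\omega\,dz .
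$$
For $M\geq1$ the chords have bounded length, so $\omega$ varies by a bounded factor on each of them. Hence \eqref{eq:chord} gives $\int_{\mathcal O_M}v_{11}\omega\leq CM\int_{\mathcal O_M}\omega$. It follows that
\begin{equation}\label{eq:AB}
\mathcal A=\int v_{11}\omega+\int_1^\infty\Psi'(M)\int_{\mathcal O_M}v_{11}\omega\,dM
\leq C+C\eps\int_1^\infty (k\Psi)(M)\int_{\mathcal O_M}\omega\,dM\leq C+C\eps\,\mathcal B .
\end{equation}

For the opposite bound we start from the elementary inequality
$$
2k\M\leq\frac f{\bar\Lambda}\,\frac{\M^2}{v_{11}}+\frac{\bar\lambda}f\,v_{11}.
$$
Multiply it by $\Psi\omega$, integrate, and apply Lemma \ref{lem:max} with $\chi=\Psi/\bar\Lambda$. The result is
$$
\mathcal B\leq C\int\Psi\,v_{11}\Bigl(\frac f{\bar\Lambda}+\frac{\bar\lambda}f\Bigr)\omega\,dz .
$$
Split $\R^d$ into the sets $G_0:=\{\M<e\}$ and $G_i:=\{e^i\leq\M<e^{i+1}\}$, $i\geq1$. On $G_i\setminus N_{6i}$ the bracket is bounded, by \eqref{eq:Nt2} and \eqref{eq:gauge}. On $G_i\cap N_{6i}$ the bracket is at most $f+1/f$, and $\Psi v_{11}\leq Ce^{2i}$. By \eqref{eq:Nt2}, this part contributes at most $Ce^{-i}$. Altogether $\mathcal B\leq C\mathcal A+C$. Combining with \eqref{eq:AB} and fixing $\eps$ small, we conclude that $\mathcal A\leq C$. In particular
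$$
\int\Psi(v_{11})\,v_{11}\,\omega\,dz\leq C .
$$

\smallskip
\emph{Step 4: conclusion.} The same bound holds in every coordinate direction. On $\{u<-3/4\}$ the change of variables is uniformly bi-Lipschitz, and $|D^2u_j|\leq C\max_iv_{ii}$ by \eqref{eq:proj}. Hence
$$
\int_{\{u<-3/4\}}|D^2u_j|\,\Psi(|D^2u_j|)\,dx\leq C .
$$
As $\J=\infty$, we have $\Psi(s)\to\infty$ as $s\to\infty$. So the Hessians $D^2u_j$ are equi-integrable, and $u\in W^{2,1}$ near the origin. Since $s\Psi(s)$ is comparable to the convex function $\int_0^s\Psi$, \eqref{eq:sob} follows by lower semicontinuity.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:co}]
Let $\psi:=\varphi^*$, where $\varphi=+\infty$ outside $\overline{B_1}$. Then $\psi$ is finite on $\R^d$ and $\partial\psi(\R^d)\subset\overline{B_1}$. The set $K=\partial\varphi(0)$ is compact and convex. By \eqref{eq:push} we have $\mathrm P(K)=0$, so $|K|=0$.

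We first check, with the cone argument of \cite{Fi}, that $\partial\psi(\R^d)\subset B_1$. Otherwise, after a translation and a rotation, $e_1\in\partial\psi(0)$. Consider the cone $\mathcal C_\theta:=\{y=(y_1,y')\in B_1:|y'|<\theta y_1\}$. If $x\in\partial\psi(\mathcal C_\theta)$, monotonicity gives $1-x_1\leq\theta|x'|$. Since $|x'|^2\leq2(1-x_1)$, we get $|x'|\leq2\theta$ and $1-x_1\leq2\theta^2$. By \eqref{eq:push},
$$
c\,\lambda\bigl(\log\tfrac1\theta\bigr)\,\theta^{d-1}\leq\mathrm P(\mathcal C_\theta)\leq C\theta^{d+1},
$$
which is false for $\theta$ small.

Thus $\partial\varphi$ and $\partial\psi$ are mutually inverse multivalued maps between $B_1$ and $\R^d$, and they send compact sets to compact sets. The density $\mathrm u_d$ is bounded above and below on $B_1\setminus B_r$ for every $r>0$. By \eqref{eq:push}, \eqref{eq:tr1} and \eqref{eq:tr2}, the measure $\mu_\psi$ is locally $(\lambda,\Lambda)$-pinched in $\R^d\setminus K$. Likewise, $\mu_\varphi$ is locally $(1/\Lambda,1/\lambda)$-pinched in $B_1\setminus\{0\}$.

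\smallskip
$\bullet$ \emph{Proof of (a).} Suppose that $\partial\psi(y)$ is not a point. It is a compact contact set of $\varphi$ inside $B_1$, and it has at least two exposed points. One of them differs from the origin. This contradicts Proposition \ref{prop:loc}, applied with the dual gauges. Hence $\psi$ is differentiable everywhere, and therefore of class $C^1$.

\smallskip
$\bullet$ \emph{Proof of (b).} By (a), $\nabla\psi=0$ on $K$. So, for $x\in B_1\setminus\{0\}$, the set $\partial\varphi(x)$ is a compact contact set of $\psi$ disjoint from $K$. By Proposition \ref{prop:loc} it is a point. Hence $\nabla\varphi:B_1\setminus\{0\}\to\R^d\setminus K$ is continuous, and its inverse is the continuous map $\nabla\psi$.

\smallskip
$\bullet$ \emph{Proof of (c).} By (b), $\varphi$ and $\psi$ are strictly convex in every ball compactly contained in $B_1\setminus\{0\}$ and $\R^d\setminus K$, respectively. Proposition \ref{prop:sob} applies.
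\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ot}]
Choose the Kantorovich potentials $u,v$, with $T=\nabla u$, so that on all of $\R^d$
$$
u(x)=\sup_{y\in Y}\{\langle x,y\rangle-v(y)\},\qquad v(y)=\sup_{x\in X}\{\langle x,y\rangle-u(x)\}.
$$
Then $\partial u(\R^d)\subset\overline Y$. Also, for $x\in X$ and $y\in Y$, we have $y\in\partial u(x)$ if and only if $x\in\partial v(y)$. By \eqref{eq:push}--\eqref{eq:tr2}, the measure $\mu_u$ vanishes outside $\overline X$. It satisfies the upper bound in \eqref{eq:pinch} in every ball, and the lower bound in $X$.

\smallskip
$\bullet$ \emph{Proof of (a).} Let $\Sigma$ be a contact set of $u$ that meets $X$, and suppose that it is not a point. It contains no line, since $\partial u(\R^d)$ does not lie in a hyperplane. Hence it has an exposed point $x_0$. By the first assertion of Proposition \ref{prop:loc}, $x_0\in\overline X$. Pick $\hat x\in\Sigma\cap X$ different from $x_0$. As $X$ is convex, $(x_0,\hat x)\subset X$, and this contradicts the second assertion. So every contact set of $u$ that meets $X$ is a point.

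It follows that $\partial u(X)\subset Y$. Indeed, suppose that $y\in\partial u(x)\cap\partial Y$, and let $e$ be an outer normal to $Y$ at $y$. Then the contact set with slope $y$ contains the whole ray $x+\R_+e$.

Since $\J_F=\infty$, the same conclusions hold for $v$, with $X$ and $Y$ exchanged. For $x\in X$, the set $\partial u(x)\subset Y$ lies in a contact set of $v$, so it is a point. The same is true of $\partial v(y)$ for $y\in Y$. Thus $\nabla u:X\to Y$ and $\nabla v:Y\to X$ are continuous and inverse to each other.

\smallskip
$\bullet$ \emph{Proof of (b).} By (a), Proposition \ref{prop:sob} applies locally to both $u$ and $v$, and \eqref{eq:sob} gives the integral bound. Let $y=T(x)$ and $y'=T(x')$. Then
$$
v(y')-v(y)-\langle x,y'-y\rangle\leq\langle x'-x,y'-y\rangle\leq C|x-x'| .
$$
So $y'$ lies in a section of $v$ at $y$ of height $C|x-x'|$, and \eqref{eq:diam} gives the modulus of continuity. The statements for $T^{-1}$ follow by symmetry.
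\end{proof}

\section{Proof of Theorem \ref{thm:ex}}

Extend $\log\lambda$ and $\log\Lambda$ to $t<0$ as constants, and mollify them at a large fixed scale. By \eqref{eq:gauge} this changes the gauges only by bounded factors. So we may assume that they are smooth and monotone on $\R$, and that the first two derivatives of their logarithms are bounded by $1/10$.

Call a convex function $u:\R^d\to\R$ \emph{admissible} if there is a ball $B$ centered at the origin such that $u-|x|^2/2$ is constant outside a compact subset of $B$, and $\mu_u$ is $(\lambda,\Lambda)$-pinched in $B$. In this case $\nabla u$ pushes $\mu_u|_B$ to the Lebesgue measure on $B$. By \eqref{eq:push}, \eqref{eq:tr1} and \eqref{eq:tr2}, $u^*$ is then admissible for the dual gauges.

We shall construct an admissible function that is constant on a segment when $\J_Q<\infty$, and an admissible function that is not in $W^{2,1}_{\rm loc}$ when $\J<\infty$. The Legendre transform of the first one is not differentiable. Applying the first construction to the dual gauges, we therefore also get a nondifferentiable admissible function when $\J_F<\infty$. This proves the assertions about $T$.

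To obtain the measure $\mathrm P$, take a radial convex function $\psi_0$ with $\nabla\psi_0(y)=r(|y|)\,y/|y|$. Here $r:[0,\infty)\to[0,1)$ is a smooth bijection with $r'>0$ on $(0,\infty)$, $r(s)=s^d$ near $0$, and $r(s)=s$ on $[\frac12,\frac34]$. The density $\mathrm u_d(\nabla\psi_0)\det D^2\psi_0=c_d\,r'(|y|)\,|y|^{1-d}$ is locally bounded away from zero and infinity. In the annulus $\{\frac12<|y|<\frac34\}$ we have $\psi_0=|y|^2/2+{\rm const}$. Inside a small ball of this annulus, replace $\psi_0$ by a translated and rescaled admissible function, and call the result $\psi$. Then $\mathrm P:=\mathrm u_d(\nabla\psi)\,\mu_\psi$ is pinched in every ball, and $\nabla\psi$ pushes it to $\mathrm U_d$. By uniqueness $\F=\nabla\psi$, and $K=\{0\}$. It remains to give the two constructions.

\smallskip
$\bullet$ \emph{A flat segment when $\J_Q<\infty$.} Set $\alpha:=2-2/d$ and
$$
\gamma:=\lambda^{1/d},\qquad\phi(t):=\int_0^\infty e^{-(\alpha-1)s}\gamma(t+s)\,ds,\qquad\delta:=\sqrt{\phi^d/\Lambda}.
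$$
If $d\geq3$ then $\phi\approx\gamma$, while if $d=2$ then $\phi=\beta$. In both cases $\phi\geq c\gamma$ and $|\delta'|\leq\delta/4$. The assumption $\J_Q<\infty$ says precisely that $\int_0^\infty\delta<\infty$.

Define an even function $\rho$ on $\R$ by setting $\rho=0$ on $[-1,1]$ and
$$
\rho(x_1)=e^{-s}\qquad\text{when}\quad|x_1|=1+\int_s^\infty\delta,\quad s\in\R.
$$
Then $|\rho'|=\rho/\delta(s)$ and $\rho''\approx\rho/\delta(s)^2$. In particular $\rho$ is convex and of class $C^2$. For $R>0$ write $t:=\log(1/R)$, and set
$$
\Gamma(R):=R^\alpha\gamma(t),\qquad\Phi(R):=\int_0^Rr^{\alpha-1}\phi\bigl(\log\tfrac1r\bigr)\,dr .
$$
Then $\Phi''=\Gamma/R^2$, $0\leq\Gamma'\leq C\Gamma/R$ and $|\Gamma''|\leq C\Gamma/R^2$. For $x=(x_1,x')\in B_3$ define
$$
u(x):=U(x_1,R(x)),\qquad U(x_1,R):=\Phi(R)+\eps x_1^2\,\Gamma(R),\qquad R(x):=\sqrt{|x'|^2+\rho(x_1)^2}.
$$
If $\eps$ is small, then for $|x_1|\leq3$ we have $\partial_RU\approx R^{\alpha-1}\phi(t)$, and $D^2U$ is comparable to ${\rm diag}(\Gamma,\Gamma/R^2)$. Since $R(x)$ is convex, so is $u$. The function $u$ vanishes, together with its gradient, on the segment $[-e_1,e_1]$, and it is of class $C^2$ elsewhere.

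For $\xi=(\xi_1,\xi')$, differentiating $R^2$ twice gives
$$
R\,\partial_{\xi\xi}R+(\partial_\xi R)^2=|\xi'|^2+(\rho'^2+\rho\rho'')\,\xi_1^2 .
$$
Both terms on the left are nonnegative. Moreover, by the chain rule,
$$
\partial_{\xi\xi}u\approx R^{\alpha-2}\bigl(\gamma R^2\xi_1^2+\gamma(\partial_\xi R)^2+\phi\,R\,\partial_{\xi\xi}R\bigr).
$$
Hence $D^2u$ lies between $c\gamma(t)H$ and $C\phi(t)H$, where
$$H:=R^{\alpha-2}\,{\rm diag}(R^2+\rho'^2+\rho\rho'',1,\dots,1).$$
Since $d(\alpha-2)=-2$,
$$
c\,\lambda(t)\leq\det D^2u\leq C\,\phi(t)^d\Bigl(1+\frac{\rho'^2+\rho\rho''}{R^2}\Bigr).
$$
Where $\rho=e^{-s}>0$ we have $s\geq t$, so the last fraction is at most $Ce^{-2(s-t)}\delta(s)^{-2}\leq C\delta(t)^{-2}$. Therefore $\det D^2u\leq C\Lambda(t)$. As $|\{R<e^{-t}\}|\leq Ce^{-t}$, the measure $\mu_u$ is pinched in $B_3$.

Finally, let $q:=A(|x|^2-4)$, with $A$ so large that $q\leq u-1$ in $B_{3/2}$ and $q\geq u+1$ in $B_3\setminus B_{5/2}$. Let $\zeta$ be a smooth convex function with $\zeta(s)=|s|$ for $|s|\geq1$. The regularized maximum $\frac12\bigl(u+q+\zeta(u-q)\bigr)$ equals $u$ in $B_{3/2}$ and extends by $q$ outside $B_{5/2}$. In between, it is $C^2$ with positive definite Hessian. Dividing it by $2A$ gives the desired admissible function.

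\smallskip
$\bullet$ \emph{A singular Hessian when $\J<\infty$.} We use the following splitting procedure. Suppose that $D^2u=A$ on a finite union of disjoint open boxes $\Omega$. Suppose also that $A=\tau A'+(1-\tau)A''$, with $0<\tau<1$, where $A'$ and $A''$ are positive definite and differ only in the entry $(i,i)$. Let $h\in C^{1,1}(\R)$ be periodic, with $h''=(A'-A)_{ii}$ on an interval filling a fraction $\tau$ of the period, and $h''=(A''-A)_{ii}$ on the rest. Add to $u$ the function $\eta^2\chi(x)h(x_i/\eta)$, where $\chi\in C_c^\infty(\Omega;[0,1])$ equals $1$ on most of $\Omega$ and $\eta$ is small.

The new function is $C^1$-close to $u$. In $\Omega$, its Hessian lies within $O(\eta)$ of the segment $[A',A'']$. The Hessian equals $A'$ on a finite union of boxes, whose measure can be taken below $\tau|\Omega|$ and arbitrarily close to it. Note that the determinant is affine on $[A',A'']$.

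For integers $k$ set $\lambda_k:=\lambda(k)$, $\Lambda_k:=\Lambda(k)$, and
$$
a_k:=\sqrt{\lambda_k\Lambda_k},\qquad\theta_k:=\sqrt{\lambda_k/\Lambda_k},\qquad A_k:={\rm diag}\bigl(2^k,\,2^{-k}a_k,\,1,\dots,1\bigr).
$$
Then $\sum_k\theta_k<\infty$ and $a_k/2<a_{k+1}<2a_k$. Choose $k_0$ such that $\theta_k\leq1/8$ for $k\geq k_0$. We start from the quadratic $u_{k_0}:=\frac12\langle A_{k_0}x,x\rangle$ and a cube $\Omega_{k_0}$. Given $u_k$ with $D^2u_k=A_k$ on $\Omega_k$, we split twice.
\begin{itemize}
\item[-] We write the first entry $2^k$ as an average of $2^{k+1}$ and $\theta_k2^k$. The weight of the former is $\frac{1-\theta_k}{2-\theta_k}\in[\frac12(1-\theta_k),\frac12]$. The two determinants are $2a_k$ and $\lambda_k$.
\item[-] On the boxes where the first entry is now $2^{k+1}$, we write the second entry $2^{-k}a_k$ as an average of $2^{-k-1}a_{k+1}$ and $2^{-k-1}\Lambda_k$. The weight of the former is at least $1-2\theta_k$. The two determinants are $a_{k+1}$ and $\Lambda_k$.
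\end{itemize}
This produces a convex function $u_{k+1}\in C^{1,1}$ and a finite union of boxes $\Omega_{k+1}\subset\Omega_k$ on which $D^2u_{k+1}=A_{k+1}$. The difference $u_{k+1}-u_k$ is compactly supported in $\Omega_k$ and has $C^1$ norm at most $2^{-k}$. Moreover
$$
\frac{\lambda_k}2\leq\det D^2u_{k+1}\leq2\Lambda_k\ \text{ a.e.\ in }\Omega_k,\qquad\frac{1-4\theta_k}2\,|\Omega_k|\leq|\Omega_{k+1}|\leq\frac12|\Omega_k| .
$$
Since $\sum\theta_k<\infty$, we have $|\Omega_k|\approx2^{-k}$.

Let $u:=\lim u_k$. As $\sum_k\Lambda_k2^{-k}<\infty$, the functions $\det D^2u_k$ converge in $L^1_{\rm loc}$ to some $f$, and $\mu_u=f\,dx$. On $\Omega_k\setminus\Omega_{k+1}$ we have $\lambda_k/2\leq f\leq2\Lambda_k$, so $\mu_u$ is pinched. On the other hand, for all $j\geq k$,
$$
\int_{\Omega_k}\partial_{11}u_j\,dx=\int_{\Omega_k}\partial_{11}u_k\,dx=2^k|\Omega_k|\geq c .
$$
Hence the measure $\partial_{11}u$ gives mass at least $c$ to each compact set $\overline{\Omega_k}$. Since $|\overline{\Omega_k}|\to0$, this measure has a nontrivial singular part. After a linear change of variables $u$ is admissible, and the proof is complete. \qed

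\end{document}
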